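\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newenvironment{Proof}{\noindent{\bf Proof.} }{$\Box$\\}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\curl}{\mathrm{curl}\,}
\newcommand{\dv}{\mathrm{div}\,}
\newcommand{\sgn}{\mathrm{sgn}\,}
\newcommand{\br}{\langle\eta\rangle}

\numberwithin{equation}{section}

\begin{document}

\centerline{\Large Steady jets in the plane: solutions to the Navier-Stokes equations}
\smallskip
\centerline{\Large with nonzero net force and zero velocity at infinity}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.}
We study the steady Navier-Stokes equations in the plane, for a fluid at rest at infinity and a compactly supported force with nonzero mean. No symmetry is assumed. We prove that a solution exists for a nonempty open set of such forces. Its far field is a jet: the velocity decays like $|x|^{-1/3}$ in the direction of the net force and like $|x|^{-2/3}$ in all other directions, with the profile predicted by Guillod and Wittwer. Moreover, every smooth force that produces such a jet is a limit of forces for which the jet survives all small perturbations. The proof rests on a Fredholm theory for the linearization at the jet, whose local Reynolds number grows without bound at infinity.
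\medskip

\section{Introduction}

This paper concerns the system
\begin{eqnarray}
u\cdot\nabla u-\Delta u+\nabla p &=& f \qquad\textrm{in~}\R^2,\label{ns1}\\
\dv u &=& 0\qquad\textrm{in~}\R^2,\label{ns2}
\end{eqnarray}
with a compactly supported force $f$ and the condition $u\to u_\infty$ as $|x|\to\infty$. We write $F=\int f\,dx$ for the net force.

Leray \cite{Le} constructed solutions with finite Dirichlet integral in exterior domains, but in two dimensions this integral does not determine the limit at infinity. When $u_\infty\neq0$ the Oseen system helps. Finn and Smith \cite{FS} used it to solve the problem for small data, and Smith \cite{Sm} described the wake, in which $u-u_\infty$ decays like $|x|^{-1/2}$. In the whole plane, Konieczny and Mucha \cite{KM} obtained existence and the Oseen profile when $|u_\infty|$ is large compared with the force. They regard the coordinate along the stream as time. Guillod, Korobkov and Ren \cite{GKR} reached the prescribed limit in two situations: when $|u_\infty|$ is large compared with $f$, and when $u_\infty=0$ and $F=0$. Flows with $u_\infty=0$ and a known rate of decay were constructed under symmetry \cite{Ya} and near rotating flows \cite{HW,MT}. They decay at least like $|x|^{-1}$ and carry no net force.

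A general force has $F\neq0$, and for
\begin{equation}\label{ns3}
u\to0\qquad\textrm{as~}|x|\to\infty
\end{equation}
this is the case of the Stokes paradox. The Stokes solution grows logarithmically, and conservation of momentum forbids any decay faster than $|x|^{-1/2}$. So the far field is strongly nonlinear, however small $f$ is. \v Sver\'ak \cite[Section 3]{Sv} remarked that solutions are not expected to exist. Guillod and Wittwer \cite{GW,Gu} argued, by formal expansions and numerical simulations, that they do exist and that they behave like the plane jet of boundary layer theory \cite{Bi,RF}, with decay $|x|^{-1/3}$. We know of no published construction of a solution to (\ref{ns1})--(\ref{ns3}) with $F\neq0$.

Here we construct such solutions, with the predicted far field, for an open set of forces. Following \cite{Gu} we use the conformal coordinates
\begin{equation*}
\xi+i\eta=r^{1/3}e^{i\theta/3},\qquad x_1+ix_2=re^{i\theta},\quad|\theta|\le\pi .
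\end{equation*}
The plane becomes the sector $|\eta|\le\sqrt3\,\xi$. Its two sides are glued along the negative $x_1$-axis, which we call the \emph{seam}. We have $dx=e^{\ell}d\xi d\eta$, where $e^\ell=9(\xi^2+\eta^2)^2$. From now on $\nabla$, $\Delta$, $\mathrm{div}$ and integrals written without a measure refer to $(\xi,\eta)$, and derivatives in $x$ carry a subscript. We put
\begin{equation*}
t=\tanh\eta,\qquad s=1-t^2,\qquad\rho=1/s,\qquad\br=1+|\eta|,\qquad\nabla_x^\perp=(\partial_2,-\partial_1).
\end{equation*}
The function
\begin{equation*}
\Psi^o=(2\xi+\sqrt3)\,\sgn\eta-\frac{2}{\sqrt3}\eta-\frac{\sqrt3}{\pi}\theta
\end{equation*}
is harmonic off the positive $x_1$-axis. Indeed, if $\theta$ is taken in $(0,2\pi)$, it equals $\frac4{\sqrt3}r^{1/3}\sin\frac{\pi-\theta}3+\frac{\sqrt3}\pi(\pi-\theta)$. The stream function of the jet is
\begin{equation}\label{Psi}
\Psi=\Psi^o+\chi_*(\theta)\left((2\xi+\sqrt3)(t-\sgn\eta)+\sqrt3\,\eta s\right)\qquad\textrm{for~}\xi\geq1,
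\end{equation}
extended smoothly to $\R^2$ as an odd function of $x_2$. Here $\chi_*$ is smooth and even, equal to $1$ for $|\theta|\le\pi/2$ and to $0$ for $|\theta|\geq3\pi/4$.

\begin{Definition}\label{spaces}
Let $\delta=1/10$ and $[h]=\sup_{a\geq1}a^\delta\big(\int_{a<\xi<2a}|h|^2\big)^{1/2}$. The space $\X$ consists of the functions $\phi\in H^3_{loc}(\R^2)$ for which
\begin{equation*}
\|\phi\|_\X=\|\phi\|_{H^3(\xi<2)}+[s^{1/2}\phi]+[\nabla\phi]+[\rho^{1/2}\Delta\phi]+[\rho^{1/2}\nabla\Delta\phi]<\infty .
\end{equation*}
For a force $f$, let $G=(G^\xi,G^\eta)$ be the components of $e^{3\ell/2}(-f_2,f_1)$ in the orthonormal frame of the coordinates $(\xi,\eta)$. The space $\Y$ is the completion of $C_c^\infty(\R^2;\R^2)$ in the norm
\begin{equation*}
\|f\|_\Y=\|f\|_{L^2(\xi<2)}+[\rho^{1/2}G]+\sup_{a\geq1}\ \sup_\kappa\ a^\delta\left|\int\kappa(\xi)G^\xi\right|,
\end{equation*}
where $\kappa\in H^1_0(a,2a)$ and $\|\kappa'\|_{L^2}\le1$. The norms on $\{\xi<2\}$ are taken in the variable $x$.
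\end{Definition}

A rotation and the scaling $u\mapsto\lambda u(\lambda x)$, $f\mapsto\lambda^3f(\lambda x)$ bring any $F\neq0$ to $F_*=\frac{16}9e_1$.

\begin{Definition}
Let $F\neq0$. A solution of (\ref{ns1})--(\ref{ns2}) is a \emph{jet solution} if, after this normalization, $u=\nabla_x^\perp(\Psi+\phi)$ with $\phi\in\X$. Given a disc $B$, a force $f_0\in C_c^\infty(B)$ is \emph{stable} if every $f\in L^2(B)$ sufficiently close to $f_0$ in $L^2$ has a jet solution.
\end{Definition}

The main result is the following.

\begin{Theorem}\label{main}
(a) For every $F\neq0$ there are a disc $B$ and a stable force $f_0\in C_c^\infty(B)$ with $\int f_0\,dx=F$.

(b) Let $B$ be any disc. Every $f_0\in C_c^\infty(B)$ that has a jet solution is a limit in $C^\infty$ of stable forces.
\end{Theorem}

The second theorem gives the spatial structure of these solutions. In particular they satisfy (\ref{ns3}).

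\begin{Theorem}\label{profile}
Let $u$ be a jet solution. Choose the axes so that $F=|F|e_1$, and let $\lambda=9|F|/16$. Then $\nabla_xu\in L^2(\R^2)$ and
\begin{equation*}
u(x)=\lambda(\nabla_x^\perp\Psi)(\lambda x)+O(|x|^{-7/10}).
\end{equation*}
In particular
\begin{equation*}
u(x)=\frac{2\lambda^{2/3}}{3r^{1/3}}\,\mathrm{sech}^2\!\left((\lambda r)^{1/3}\sin\frac\theta3\right)e_1+O(r^{-2/3}).
\end{equation*}
\end{Theorem}

The last formula is the asymptote proposed in \cite{GW,Gu}. The first one also identifies the term of order $r^{-2/3}$, which describes the fluid drawn into the jet.

Theorem \ref{main} has limits. The stable forces come from a genericity argument and are not explicit. By scaling, they can be arbitrarily small in $L^1\cap L^\infty$. But we do not prove solvability for all small forces on a fixed disc, and we do not prove uniqueness.

The main task is to invert the linearization at $\Psi$. As in \cite{KM}, the coordinate along the stream acts as time, though now the stream is created by the force itself. The local Reynolds number is $\xi$, and as $\xi\to\infty$ the problem separates into three parts:
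\begin{itemize}
\item a parabolic equation inside the jet;
\item the Laplace equation outside it;
\item a second order equation for the position of the centre line.
\end{itemize}
The third part is absent for symmetric flows. It is invisible in the boundary layer equations, which are invariant under arbitrary sideways displacements of the jet. We recover it from the vorticity flux.

Several ingredients have precedents. The factorization of the Rayleigh operator is related to the quotient estimates in the theory of steady Prandtl layers \cite{GI,IM}. The spectrum of the parabolic part is that of the porous medium equation at the Barenblatt solution \cite{An}. The energy multiplier combines enstrophy and energy in the manner of Arnold \cite{Ar}. Our genericity argument uses rapidly oscillating perturbations, as in Henry \cite{He}, and the cubic term it isolates is akin to the effect found in \cite{FSS}.

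Section \ref{aux} introduces the linear systems and collects the facts used in Section \ref{res}, where the theorems are proved. The a priori estimate and the computation with oscillating perturbations are postponed to Section \ref{lem}.

\section{Auxiliary systems}\label{aux}

\subsection{Derivation of the linear systems}

For $u=\nabla_x^\perp\psi$ the system (\ref{ns1})--(\ref{ns2}) is equivalent to
\begin{equation*}
\mathcal N(\psi):=-\Delta_x^2\psi+\nabla_x^\perp\psi\cdot\nabla_x\Delta_x\psi=\curl f:=\partial_2f_1-\partial_1f_2 .
\end{equation*}
We have $\mathcal N(\Psi+\phi)=\mathcal N(\Psi)+\mathcal L\phi+\curl Q(\phi,\phi)$, where $\mathcal L$ is the linearization at $\Psi$ and $Q$ is the symmetric bilinear form with $Q(\phi,\phi)=-\Delta_x\phi\,\nabla_x\phi$. Set
\begin{equation*}
U=(\Psi_\eta,-\Psi_\xi),\qquad W=\Delta\Psi,\qquad v=(\phi_\eta,-\phi_\xi),\qquad\varpi=\Delta\phi .
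\end{equation*}
By conformal invariance, $\mathcal L\phi=\curl f$ reads
\begin{equation}\label{J}
\dv(e^{-\ell}J)=0,\qquad J=-\nabla\varpi+\varpi\nabla\ell+\varpi U+Wv-G .
\end{equation}

Recall that $t'=s$, $s'=-2ts$ and $s''=(4-6s)s$. In the sector $\Sigma=\{|\theta|\le\pi/2,\ \xi\geq1\}$, with $\sigma=\sqrt3(2s+\eta s')$,
\begin{equation}\label{inS}
U=\Big(2\xi s+\sigma-\frac2{\sqrt3},\,-2t\Big)-\frac{\sqrt3}\pi(\theta_\eta,-\theta_\xi),\qquad W=2\xi s'+\sigma' .
\end{equation}
Outside $\Sigma$ we have $\xi\le C|\eta|$. Hence on the whole of $\{\xi\geq1\}$
\begin{equation}\label{UW}
\begin{gathered}
U=\Big(2\xi s-\frac2{\sqrt3},\,-2t\Big)+O(\br s+\xi^{-1}),\\
|W-2\xi s'|+|\nabla(W-2\xi s')|\le C\br s .
\end{gathered}
\end{equation}
In the original variables this gives
\begin{equation}\label{lead}
\nabla_x^\perp\Psi=\tfrac23r^{-1/3}s\,e_1+O(r^{-2/3}).
\end{equation}

We shall use the operators $A=\partial_\eta+2t$ and $A^*=-\partial_\eta+2t$. They satisfy
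\begin{equation*}
As=0,\qquad A^*A=-\partial_\eta^2+4-6s,\qquad AA^*=-\partial_\eta^2+4-2s .
\end{equation*}
We write $b=A\phi$. Thus $b$ does not see a sideways displacement $\phi=y(\xi)s$ of the jet.

To bound the index of $\mathcal L$ we use a \textbf{truncated system} in the bounded Lipschitz domain $\mathcal D_L=\{\xi<L\}$, with boundary $S=\{\xi=L\}$. The unknowns are $\phi,\omega\in H^1(\mathcal D_L)$ and a number $\beta$. For all $h\in H^1(\mathcal D_L)$ we require
\begin{gather}
\int\nabla\phi\cdot\nabla h+\int e^\ell\omega h=\beta\int_Ssh\,d\eta,\label{T1}\\
\int(\nabla\omega+e^{-\ell}G)\cdot\nabla h+\int\big(U\cdot\nabla\omega+v\cdot\nabla(e^{-\ell}W)\big)h+\int_S\omega h\,d\eta=0 .\label{T2}
\end{gather}
So $\varpi=e^\ell\omega$, equation (\ref{J}) holds in $\mathcal D_L$, and $\phi_\xi=\beta s$ on $S$. We add three constraints on the rectangle $R_L=(L/2,L)\times(-1,1)$:
\begin{equation}\label{T3}
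\int_{R_L}b=\int_{R_L}\eta b=\int_{R_L}\phi=0 .
\end{equation}
By a solution with $L=\infty$ we mean a function $\phi\in\X$ with $\mathcal L\phi=\curl f$, and then $\beta=0$.

\subsection{Main estimates}

\begin{Lemma}\label{resid}
There is $f_\Psi\in\Y$ with $\mathcal N(\Psi)=\curl f_\Psi$.
\end{Lemma}

\begin{Proof}
Since $\ell$ is harmonic,
\begin{equation*}
\mathcal R:=e^{2\ell}\mathcal N(\Psi)=-\Delta W+2\nabla\ell\cdot\nabla W-|\nabla\ell|^2W+U\cdot\nabla W-(U\cdot\nabla\ell)W .
\end{equation*}
Let $\mathcal H=\partial_\eta^2+2t\partial_\eta+6s$ and $g=\sigma-\frac2{\sqrt3}=-\frac2{\sqrt3}(1-3s+3\eta ts)$. In $\Sigma$, formula (\ref{inS}) gives
\begin{equation*}
\mathcal R=-2\xi\,\mathcal Hs'-(\mathcal Hg)'+O(\xi^{-1}\br^4s).
\end{equation*}
A computation shows that $\mathcal Hs'=0$ and $\mathcal H(3\eta ts)=6s(1-2t^2)=-\mathcal H(1-3s)$, so $\mathcal Hg=0$. Outside $\Sigma$ we use $\xi\le C|\eta|$. Thus $|\mathcal R|\le C\xi^{-1}\br^4s$ for $\xi\geq1$. Moreover $\mathcal R$ is odd in $\eta$ and vanishes near the seam.

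Take $G^\xi=0$ and $G^\eta=e^\ell\int_{-\sqrt3\xi}^\eta e^{-\ell}\mathcal R\,d\eta$, multiplied by a function of $\xi$ that vanishes for $\xi\le1$ and equals $1$ for $\xi\geq2$. Then $G$ satisfies the same bound as $\mathcal R$. The norm of $\rho^{1/2}G$ on $\{a<\xi<2a\}$ is $O(a^{-1/2})$, so the corresponding force is in $\Y$. What remains of $\mathcal N(\Psi)$ is smooth, odd and compactly supported. It is therefore the curl of a field in $C_c^\infty$.
\end{Proof}

\begin{Lemma}\label{quad}
For $\phi\in\X$ and $a\geq1$,
\begin{equation}\label{pt}
\sup_{a<\xi<2a}|\nabla\phi|+\Big(\int_{a<\xi<2a}|\nabla^2\phi|^2\Big)^{1/2}\le Ca^{-\delta}\|\phi\|_\X .
\end{equation}
The form $Q:\X\times\X\to\Y$ is bounded, and $Q(\phi_0,\cdot)$ is compact for each $\phi_0\in\X$.
\end{Lemma}

\begin{Proof}
Estimate (\ref{pt}) follows from interior estimates for the Laplacian on discs of fixed size in the variables $(\xi,\eta)$. The seam causes no difficulty, because the two sides are glued by an isometry.

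The force $Q(\phi,\phi)$ has $G=\varpi v$. By (\ref{pt}), the norm of $\rho^{1/2}G$ on $\{a<\xi<2a\}$ is at most $Ca^{-2\delta}\|\phi\|_\X^2$. For the last term of the $\Y$-norm we use
\begin{equation*}
G^\xi=\phi_\eta\Delta\phi=(\phi_\xi\phi_\eta)_\xi+\tfrac12(\phi_\eta^2-\phi_\xi^2)_\eta .
\end{equation*}
Insert a cut-off equal to $1$ for $|\eta|\le a/4$ and to $0$ for $|\eta|\geq a/2$. This changes $\int\kappa G^\xi$ by an exponentially small amount. Integration by parts bounds the rest by
\begin{equation*}
C\int_{|\eta|<a/2}\big(|\kappa'|+a^{-1}|\kappa|\big)|\nabla\phi|^2\le C\|\kappa'\|_{L^2}\|\nabla\phi\|_{L^\infty_\xi L^2_\eta}\|\nabla\phi\|_{L^2}\le Ca^{-2\delta}\|\phi\|_\X^2 .
\end{equation*}
By polarization, the part of $Q(\phi_0,\phi)$ in $\{\xi>a\}$, cut off smoothly, has $\Y$-norm at most $Ca^{-\delta}\|\phi_0\|_\X\|\phi\|_\X$. On bounded sets $\phi\mapsto Q(\phi_0,\phi)$ is compact from $H^3$ to $L^2$. All assertions follow.
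\end{Proof}

Consider the Banach space $\Z=\{(\phi,h)\in\X\times\Y:\ \mathcal L\phi=\curl h\}$ and the polynomial map
\begin{equation*}
\mathcal M:\Z\to\Y,\qquad\mathcal M(\phi,h)=f_\Psi+h+Q(\phi,\phi).
\end{equation*}
The function $\Psi+\phi$, with $\phi\in\X$, solves the problem with force $f\in\Y$ exactly when $f=\mathcal M(\phi,h)$ for some $h$ with $(\phi,h)\in\Z$. Since $\int|f|\,dx=\int e^{-\ell/2}|G|$, the space $\Y$ embeds in $L^1$. Let $\Y_0$ be its subspace of forces with zero mean.

\begin{Lemma}\label{mean}
$\mathcal M$ takes values in $f_\Psi+\Y_0$, and $\int f_\Psi\,dx=F_*$.
\end{Lemma}

\begin{Proof}
Let $f=\mathcal M(\phi,h)$ and $u=\nabla_x^\perp(\Psi+\phi)$. Let $\zeta_R=\nabla_x^\perp(l(x)\chi(x/R))$, where $l$ is linear and $\chi\in C_c^\infty$ equals $1$ near $0$. Then
\begin{equation*}
\int f\cdot\zeta_R\,dx=-\int u\otimes u:\nabla_x\zeta_R\,dx-\int u\cdot\Delta_x\zeta_R\,dx .
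\end{equation*}
By (\ref{pt}), $u$ has the form (\ref{lead}). So only the part $\frac49r^{-2/3}s^2e_1\otimes e_1$ of $u\otimes u$ contributes as $R\to\infty$. It concentrates on the positive $x_1$-axis, with line density $\frac43\int s^2d\eta=\frac{16}9$. The limit of the right-hand side is $F_*\cdot\nabla_x^\perp l$.
\end{Proof}

\begin{Lemma}\label{fred}
At every point, the derivative $D\mathcal M:\Z\to\Y_0$ is a Fredholm operator of nonnegative index.
\end{Lemma}

\begin{Proof}
By Lemma \ref{quad}, $D\mathcal M$ is a compact perturbation of $\Pi(\phi,h)=h$. So it suffices to show that $\Pi:\Z\to\Y$ is Fredholm of index at least $-2$.

We use Lemma \ref{apriori}. By the Rellich theorem, the last term in that estimate can be replaced by $|\mathcal P\phi|$. Here $\mathcal P\phi\in\R^N$ consists of finitely many Fourier coefficients of $\phi$ on $\{\xi<a_0\}$. Thus
\begin{equation}\label{est}
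\|\phi\|_{\X(\mathcal D_L)}\le C(\|f\|_\Y+|\mathcal P\phi|)
\end{equation}
for all large $L\le\infty$. With $L=\infty$ this shows that $\mathcal P$ is injective on $\ker\Pi$. In particular the kernel has finite dimension.

Let $L<\infty$. For fixed $\beta$, equations (\ref{T1})--(\ref{T2}) are a compact perturbation of two coercive Neumann problems, so they have index $0$. Add the unknown $\beta$, the constraints (\ref{T3}) and the condition $\mathcal P\phi=z$. The resulting system has index $-2-N$, and it is injective by (\ref{est}). Hence it is solvable whenever $(f,z)$ satisfies $N+2$ linear conditions.

Every subspace of $\Y\times\R^N$ of dimension $N+3$ therefore contains a unit vector $(f_L,z_L)$ for which the truncated system is solvable. Let $L\to\infty$ along a subsequence and use (\ref{est}). We obtain a unit vector of that subspace in the range of $(\Pi,\mathcal P)$. So this range has codimension at most $N+2$. Its codimension equals $\mathrm{codim\,ran}\,\Pi+N-\dim\ker\Pi$, and the claim follows.
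\end{Proof}

The derivative $D\mathcal M(\phi,h)$ does not depend on $h$. We call it the derivative at $\phi$.

\begin{Lemma}\label{onto}
Let $(\phi_0,h_0)\in\Z$ with $\phi_0$ smooth, and let $B$ be a disc. There is $w_0\in C_c^\infty(B)$, arbitrarily small in any given $C^k$, such that the derivative at $\phi_0+w_0$ maps $\Z$ onto $\Y_0$.
\end{Lemma}

\begin{Proof}
In a small open $C^k$-ball of $C_c^\infty(B)$, choose $w_0$ so that the codimension of the range is minimal. Let $\mathcal T$ be the derivative at $\phi_0+w_0$, and suppose that it is not onto. By Lemma \ref{fred} its kernel contains some $(\phi,h)$ with $\phi\neq0$. There is also $\Lambda\in\Y^*$ that annihilates the range of $\mathcal T$ but not $\Y_0$.

On compactly supported forces, $\Lambda(f)=\int f\cdot v^*dx$ with $v^*\in L^2_{loc}$. Since $\Lambda$ annihilates gradients, $v^*=\nabla_x^\perp\phi^*$. Let $e^*$ be the symmetric part of $\nabla_xv^*$ and let $u=\nabla_x^\perp(\Psi+\phi_0+w_0)$. Testing $\Lambda$ on images of compactly supported functions gives the adjoint equation
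\begin{equation*}
\curl(\Delta_xv^*+2e^*u)=0 .
\end{equation*}
So $\phi^*$ is smooth, and so is $\phi$. Lemma \ref{osc} shows that minimality forces
\begin{equation}\label{ev}
e^*\,\nabla_x^\perp\phi=0\qquad\textrm{in~}B .
\end{equation}

We now use unique continuation \cite{Pr}: a smooth function on $\R^2$ that satisfies $|\Delta_x^2g|\le C\sum_{|\alpha|\le3}|\partial^\alpha g|$ locally, and vanishes on an open set, vanishes identically. Constants solve the linearized equation, and nonzero constants are not in $\X$. Hence $\nabla_x\phi\neq0$ on some disc inside $B$. The matrix $e^*$ is symmetric and traceless, so it is either invertible or zero. By (\ref{ev}), $v^*$ is a rigid motion on that disc. Rigid motions solve the adjoint equation, so $\phi^*=cr^2+{}$an affine function on all of $\R^2$.

Take the forces with $G=a^{-3/2-\delta}(g(\xi/a,\eta),0)$, where $g\geq0$ is a fixed bump function supported in $(1,2)\times(-1,1)$. They are bounded in $\Y$ as $a\to\infty$, while
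\begin{equation*}
\int f\cdot\nabla_x^\perp r^2\,dx=\frac23\int\xi G^\xi\to\infty .
\end{equation*}
Therefore $c=0$. Then $v^*$ is constant and $\Lambda$ vanishes on $\Y_0$, a contradiction.
\end{Proof}

\section{Main results}\label{res}

\subsection{The proof of Theorem \ref{main}}

Suppose that $D\mathcal M$ is onto at a point of $\Z$. Its kernel is finite dimensional, so the inverse function theorem applies on a complement of the kernel. Hence the image of $\mathcal M$ contains a neighbourhood, in $f_\Psi+\Y_0$, of the image of that point.

Next, any $f_0\in C_c^\infty(B)$ in the interior of the image of $\mathcal M$ is stable. Indeed, let $f\to f_0$ in $L^2(B)$. Then $\int f\,dx\to F_*$, so the rotation and the scaling that normalize $f$ tend to the identity. The normalized forces are supported in a fixed disc and converge to $f_0$ in $L^2$, hence in $\Y$. They lie in $f_\Psi+\Y_0$ by Lemma \ref{mean}, so they eventually belong to the image of $\mathcal M$.

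(a) We may assume $F=F_*$. By Lemma \ref{onto} with $\phi_0=0$, the image of $\mathcal M$ has nonempty interior in $f_\Psi+\Y_0$. Smooth compactly supported forces with mean $F_*$ are dense in this affine space. So one of them lies in the interior, and it is stable.

(b) Normalize $f_0$, and let $\Psi+\phi_0$ be the stream function of its jet solution. It is smooth by elliptic regularity. Take $w_0$ from Lemma \ref{onto}, and write $u_0=\nabla_x^\perp(\Psi+\phi_0)$ and $z=\nabla_x^\perp w_0$. Then $u_0+z$ solves the problem with the force
\begin{equation*}
f_1=f_0-\Delta_xz+u_0\cdot\nabla_xz+z\cdot\nabla_xu_0+z\cdot\nabla_xz\ \in\ C_c^\infty(B).
\end{equation*}
This force is in the interior of the image of $\mathcal M$, so it is stable. It is as close to $f_0$ as we wish in any $C^k$. $\Box$

\subsection{The proof of Theorem \ref{profile}}

By scaling we may take $\lambda=1$. Estimate (\ref{pt}) gives
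\begin{equation*}
|\nabla_x\phi|=e^{-\ell/2}|\nabla\phi|\le Cr^{-2/3-\delta/3}=Cr^{-7/10}.
\end{equation*}
This is the first formula, and the second follows from (\ref{lead}). For $\psi=\Psi+\phi$ and $\xi\geq1$ we have $|\nabla_x^2\psi|\le Ce^{-\ell}(|\nabla^2\psi|+\xi^{-1}|\nabla\psi|)$. By (\ref{Psi}) and (\ref{pt}), the Dirichlet integral of $u$ over $\{a<\xi<2a\}$ is $O(a^{-1})$. These contributions are summable over dyadic $a$. $\Box$

\section{Main Lemmas}\label{lem}

The key estimate is uniform in the size of the truncated domain. In it, $\X(\mathcal D_L)$ denotes the norm of $\X$ with all integrals restricted to $\mathcal D_L$.

\begin{Lemma}\label{apriori}
There are $C$ and $a_0$ such that, for $2a_0\le L\le\infty$, every solution of (\ref{T1})--(\ref{T3}) satisfies
\begin{equation*}
\|\phi\|_{\X(\mathcal D_L)}\le C\big(\|f\|_\Y+\|\phi\|_{L^2(\xi<a_0)}\big).
\end{equation*}
\end{Lemma}

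We argue by contradiction, and the proof occupies Lemmas \ref{outer}--\ref{energy}. Suppose there are solutions $\phi_n$, with $L_n\to\infty$, such that $\|\phi_n\|_{\X(\mathcal D_{L_n})}=1$, $f_n\to0$ in $\Y$ and $\phi_n\to0$ in $L^2_{loc}$. By interior estimates $\phi_n\to0$ in $H^3_{loc}$. So a fixed part of the norm is attained on regions $\{a_n<\xi<2a_n\}$ with $a_n\to\infty$. Along a subsequence one of two cases occurs:
\begin{itemize}
\item the \emph{interior case}, $L_n/a_n\to\infty$, in which we put $\mathcal I=(0,\infty)$;
\item the \emph{boundary case}, $L_n/a_n$ bounded, in which we reset $a_n=L_n$ and put $\mathcal I=(0,1]$.
\end{itemize}
Multiply $\phi_n$, $\beta_n$ and $f_n$ by $a_n^\delta$, and drop the index $n$. For a compact interval $I\subset\mathcal I$, let $\|\cdot\|_I$ be the norm of $L^2(d\xi d\eta)$ over $\{\xi\in aI\}$, and set
\begin{equation*}
\mathcal E_I=\|s^{1/2}\phi\|_I+\|\nabla\phi\|_I+\|\rho^{1/2}\varpi\|_I+\|\rho^{1/2}\nabla\varpi\|_I .
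\end{equation*}
Then
\begin{equation}\label{blocks}
\mathcal E_{[X,2X]}\le CX^{-\delta}\qquad\textrm{for~}1/a\le X\le L/(2a).
\end{equation}
The force terms tend to zero on every $aI$. We shall prove that $\mathcal E_I\to0$ for every $I$, which is the contradiction.

In the boundary case we always take $1\in I$. Constants may depend on $I$. We fix a compact neighbourhood $I'$ of $I$ in $\mathcal I$ and a cut-off $\chi=\chi_1(\xi/a)\chi_2(\eta/a)$ supported in $\Sigma$. Here $\chi_1=1$ on $I$ and $\chi_1=0$ off $I'$, while $\chi_2$ is even, nonincreasing in $|\eta|$, and equal to $1$ near $0$.

Two elementary facts will be used. The first is
\begin{equation}\label{elem}
\phi(\xi,\eta)^2\le C\br\int(s\phi^2+\phi_\eta^2)\,d\eta .
\end{equation}
For the second, fix $e\in C_c^\infty(-1,1)$ with $\int es\,d\eta=1$, and let $V(\xi)=\int e\phi\,d\eta$. Then $V'(L)=\beta$ and $V''=\int(e\varpi-e''\phi)\,d\eta$. Hence, for $L<\infty$,
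\begin{equation}\label{beta}
|\beta|\le C\|V\|_{H^3(L/2,L)}\le C(a/L)^\delta .
\end{equation}

We begin with the flow outside the jet.

\begin{Lemma}\label{outer}
$\|\phi\|_I\le Ca^{1/2}$.
\end{Lemma}

\begin{Proof}
Let $R=r^{1/3}$ and $\gamma(\theta)=|\theta|(2\pi-|\theta|)$. The function $\gamma$ is smooth across the seam. Put
\begin{equation*}
T=\min\{(R/a)^{5/4},1\}\,\gamma+C_0(R/L)^{5/4}\gamma .
\end{equation*}
Off the axis $\eta=0$ we have $\Delta(R^\nu\gamma)=R^{\nu-2}(\nu^2\gamma-18)$, and $\frac{25}{16}\pi^2<18$. So $T$ is superharmonic off the axis, and $-\Delta T\geq ca^{-2}$ there for $\xi\in aI$.

Let $\vartheta=\theta/3\in(0,\pi/3]$. The function $\gamma\cos\vartheta-\gamma_\vartheta\sin\vartheta$ vanishes at $0$ and has derivative $(18-\gamma)\sin\vartheta\geq0$. Therefore $\partial_\xi(R^{5/4}\gamma)\geq\frac18R^{1/4}\gamma$. Since $|\gamma_\xi|\le C\gamma/R$, a large constant $C_0$ makes $T_\xi\geq0$ on $S$.

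Taking $h=T\phi$ in (\ref{T1}) we get
\begin{multline}\label{Tid}
\int T|\nabla\phi|^2+\frac12\int_{\eta\neq0}\phi^2(-\Delta T)\\
\le-\int T\phi\varpi+\int\phi(\xi,0)^2\,T_\eta(\xi,0+)\,d\xi+|\beta|\int_SsT|\phi|\,d\eta .
\end{multline}
If $L=\infty$, we first cut $T$ off at a large radius. The error tends to zero with the radius, by (\ref{elem}).

For $\xi\sim aX$ we have $T\le Ca^{-1}|\eta|\big(\min\{X^{1/4},X^{-1}\}+(a/L)^{5/4}X^{1/4}\big)$. By (\ref{blocks}) and (\ref{elem}), this dyadic region contributes to the right-hand side of (\ref{Tid}) at most
\begin{equation*}
Ca^{-1}X^{-1/5}\big(\min\{X^{1/4},X^{-1}\}+(a/L)^{5/4}X^{1/4}\big).
\end{equation*}
Summed over dyadic $X\le L/a$, the first part gives a convergent series, and the second gives $Ca^{-1}(a/L)^{6/5}$. The region $\xi<2$ contributes $O(a^{-5/4+1/5})=o(a^{-1})$. By (\ref{beta}) and the trace theorem, the boundary term is at most $Ca^{-1}(a/L)^{6/5}$. So the right-hand side is $O(a^{-1})$, and the lemma follows.
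\end{Proof}

The next two lemmas show that $\phi$ varies slowly along the jet.

\begin{Lemma}\label{slowb}
$\|s^{1/2}\chi b_\xi\|_{I'}\le C/a$.
\end{Lemma}

\begin{Proof}
Split $J=J_0+E$, with $J_0=2\xi(s\varpi+s'\phi_\eta,\,-s'\phi_\xi)$. By (\ref{UW}),
\begin{equation*}
|E|\le C(|\nabla\varpi|+|\varpi|+\br s|\nabla\phi|)+|G| .
\end{equation*}
Equation (\ref{J}) says that $\dv J=\nabla\ell\cdot J$. It becomes
\begin{equation}\label{ray}
2\xi s\,(\partial_\xi^2-A^*A)\phi_\xi=-\dv E+E_0,\qquad E_0=\nabla\ell\cdot J-2(s\varpi+s'\phi_\eta),
\end{equation}
where $\|\rho^{1/2}E\|_{I'}+\|\rho^{1/2}E_0\|_{I'}\le C$.

Let $\|\rho^{1/2}h\|_{L^2}\le1$. In the flat half-plane $\{\xi<L\}$, or in the plane if $L=\infty$, solve $(-\partial_\xi^2+AA^*)g=h$ with $g=0$ for $\xi=L$. The substitution $g=s^{1/2}q$ turns this into
\begin{equation*}
-\Delta q+2tq_\eta+3q=\rho^{1/2}h .
\end{equation*}
The quadratic form of this operator is $\int|\nabla q|^2+(3-s)q^2$. So the problem is solvable, and $\|q\|_{H^2}\le C$.

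Test (\ref{ray}) with $\xi^{-1}\rho A^*(\chi g)$. This function vanishes on $S$, and its product with $s^{1/2}$ is $O(1/a)$ in $H^1$. On $S$ we have $b_\xi=\beta As=0$, and $\phi$ is of class $H^3$ up to $S\cap\Sigma$. So integration by parts produces no boundary terms, and
\begin{equation*}
\int b_\xi\,(-\partial_\xi^2+AA^*)(\chi g)=O(1/a).
\end{equation*}
The terms containing derivatives of $\chi$ are $O(1/a)$, as one sees by writing $b_\xi=A\phi_\xi$ and moving $A$ to the other factor. Thus $|\int\chi b_\xi h|\le C/a$, which proves the lemma.
\end{Proof}

\begin{Lemma}\label{slow}
For every $N$, the norm of $\phi_\xi$ in $L^2(aI\times(-N,N))$ is at most $C_N/a$.
\end{Lemma}

\begin{Proof}
Testing (\ref{T2}) with functions of $\xi$ alone shows that the vorticity flux vanishes:
\begin{equation*}
\int e^{-\ell}J^\xi\,d\eta=0\qquad\textrm{for almost every~}\xi .
\end{equation*}
By (\ref{inS}), with $c_*=4-3\sqrt3/\pi$, we have in $\Sigma$
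\begin{equation*}
J^\xi=(2\xi s+\sigma)\phi_{\xi\xi}+\big((2\xi s+\sigma)\phi_\eta\big)_\eta-\varpi_\xi+\Big(-\frac2{\sqrt3}+\frac{c_*}\xi+O\big(\tfrac{\eta^2}{\xi^3}\big)\Big)\varpi-G^\xi .
\end{equation*}
Also $9\xi^4e^{-\ell}=1-2\eta^2/\xi^2+O(\eta^4/\xi^4)$, and the part of the flux where $\chi_2\neq1$ is exponentially small. Put
\begin{equation*}
Y=\int\chi_2s\phi\,d\eta,\qquad Y_1=\int\chi_2\sigma\phi\,d\eta,\qquad Z=\int\chi_2\varpi\,d\eta .
\end{equation*}
We obtain the equation for the centre line:
\begin{multline}\label{line}
2\xi Y''+Y_1''-\frac2{\sqrt3}Z-Z'+\frac{c_*}\xi Z\\
=\frac4\xi\int\chi_2\eta^2(s\varpi+s'\phi_\eta)\,d\eta+\int G^\xi d\eta+O(a^{-2}),
\end{multline}
where the remainder is measured in $L^2(aI)$.

We claim that, for $\kappa\in C_c^\infty$ supported in the interior of $aI$,
\begin{equation}\label{circ}
\Big|\int\kappa Z\,d\xi\Big|\le C\|\kappa'\|_{L^2}.
\end{equation}
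Normalize $\|\kappa'\|_{L^2}=1$. In the boundary case, extend $\kappa$ evenly across $\xi=L$. Let $K$ be its Poisson extension to $\eta>0$ and to $\eta<0$. For each $\eta$, the norms in $L^2(d\xi)$ satisfy
\begin{equation*}
\|\nabla K\|\le C,\qquad\|K\|\le Ca,\qquad\|K-\kappa\|\le C|\eta| .
\end{equation*}
In the boundary case we also have $K_\xi=0$ and $|K|\le C|\eta|^{1/2}$ on $S$. Hence
\begin{equation*}
\int\kappa Z\,d\xi=\int\chi K\Delta\phi+O(1)=\int\phi\,\Delta(\chi K)+\beta\int_S\chi Ks\,d\eta+O(1).
\end{equation*}
The distribution $\Delta(\chi K)$ has two parts. One is a density on the axis, bounded in $L^2(d\xi)$. The other is $2\nabla\chi\cdot\nabla K+K\Delta\chi$, whose $L^2$ norm is $O(a^{-1/2})$. So (\ref{circ}) follows from (\ref{elem}), (\ref{beta}) and Lemma \ref{outer}.

Now test (\ref{line}) with $\kappa$. The functions $Y_1'$ and $Z$ are bounded in $L^2(aI)$, and $\|\kappa\|_{L^2}\le Ca\|\kappa'\|_{L^2}$. The force term is controlled by the last part of the $\Y$-norm. With (\ref{circ}) this gives $|\int\kappa\,\xi Y''d\xi|\le C\|\kappa'\|_{L^2}$. So $Y'$ is within $C/a$ of a constant in $L^2(aI)$. Since $Y$ is bounded in $L^2(aI)$, it follows that $\|Y'\|_{L^2(aI)}\le C/a$.

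Finally, $(\rho\phi)_\eta=\rho b$, and therefore
\begin{equation*}
\phi_\xi=s\,\phi_\xi(\xi,0)+s\int_0^\eta\rho\,b_\xi\,d\eta .
\end{equation*}
Multiplying by $\chi_2s$ and integrating in $\eta$, we find
\begin{equation*}
|\phi_\xi(\xi,0)|\le C|Y'|+C\int\chi_2s|b_\xi|\,d\eta .
\end{equation*}
Lemma \ref{slowb} now completes the proof.
\end{Proof}

In the boundary case, Lemma \ref{slow} gives $\|V'\|_{L^2(L/2,L)}\le C/L$. We interpolate with (\ref{beta}), using $\|V'\|_{L^\infty}\le C\|V'\|_{L^2}^{3/4}\|V'\|_{H^2}^{1/4}$. This yields
\begin{equation}\label{beta2}
L\beta^2\le CL^{-1/2}\to0 .
\end{equation}

\begin{Lemma}\label{limit}
Along a subsequence, $\|s^{1/2}\phi\|_I\to0$ for every $I$.
\end{Lemma}

\begin{Proof}
By Lemma \ref{slow}, the functions $a^{1/2}\phi(aX,\eta)$ are bounded in $H^1(I\times(-N,N))$ for all $I$ and $N$. A subsequence converges to some $\varphi(X,\eta)$, strongly in $L^2$ on these sets and on the axis. Denote $\partial_\eta$ by a prime and put $D=X\partial_X$. The functions $a^{1/2}\varpi(aX,\eta)$ converge weakly to $\varphi''$, and by (\ref{blocks})
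\begin{equation}\label{growth}
\int_X^{2X}\!\!\int\big(s\varphi^2+\varphi'^2+\rho\varphi''^2+\rho\varphi'''^2\big)\,d\eta\,dX\le CX^{-1/5}.
\end{equation}
So a power $X^\mu$ can occur in $\varphi$ only if $\mu\geq-3/5$, and in the interior case only if $\mu=-3/5$. By (\ref{elem}), it suffices to prove that $\varphi=0$.

\emph{The jet.} We pass to the limit in (\ref{ray}) in the sense of distributions. Each derivative in $\xi$ that is not multiplied by $\xi$ gains a factor $1/a$. The limits of $E^\eta$ and $E_0$ are $-\varphi'''-2t\varphi''$ and $6(s\varphi')'$. So
\begin{equation*}
\Big(2D(s\varphi'-s'\varphi)-6s\varphi'-2t\varphi''-\varphi'''\Big)'=0 .
\end{equation*}
After integration against a test function of $X$, the bracket belongs to $L^2(d\eta)$. Hence it vanishes. In terms of $\mathsf b=A\varphi$ this is the equation
\begin{equation*}
2s\,D\mathsf b=\mathsf b''+2s\mathsf b .
\end{equation*}
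The Legendre polynomials satisfy $(P_j(t))''=-j(j+1)sP_j(t)$, and they are complete in $L^2(s\,d\eta)$. By (\ref{growth}) we may integrate by parts in $\eta$. We find that $\int s\,\mathsf b\,P_j(t)\,d\eta$ is a multiple of $X^{1-j(j+1)/2}$. The exponents are $1,0,-2,-5,\dots$, so $\mathsf b=c_0X+c_1t$. The constants $c_0$ and $c_1$ vanish, by (\ref{growth}) in the interior case and by (\ref{T3}) in the boundary case. Thus $\varphi=y(X)s$.

\emph{The outer flow.} Multiply (\ref{Tid}) by $a$. For fixed $X$ and $\eta$, $aT(aX,\eta)$ converges to a function of the form $\tau(X)|\eta|$. The bounds in the proof of Lemma \ref{outer} show that very small and very large $X$ contribute uniformly little. The boundary term tends to zero, by (\ref{beta2}) or because $a/L\to0$. Using weak lower semicontinuity for the term $T\phi_\eta^2$, we get
\begin{equation*}
c\limsup a^{-1}\|\phi\|_I^2\le\int\tau(X)\Big(\varphi(X,0)^2-\int|\eta|(\varphi\varphi''+\varphi'^2)\,d\eta\Big)dX .
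\end{equation*}
The bracket vanishes for $\varphi=y(X)s$, because $\varphi\varphi''+\varphi'^2=\frac12(\varphi^2)''$. Hence $\|\phi\|_I=o(a^{1/2})$.

\emph{The centre line.} Test (\ref{line}) with $\kappa=a^{1/2}k(\xi/a)$, where $k$ is smooth and supported in the interior of $I$. We have
\begin{equation*}
\Big|\int\kappa Z\,d\xi\Big|=\Big|\int\phi\,\Delta(\kappa\chi_2)\Big|\le Ca^{-1/2}\|\phi\|_I\to0 .
\end{equation*}
The terms with $Z'$, $Z/\xi$, $Y_1''$ and $G$ tend to zero as well. Since $\int\eta^2(ss')'d\eta=\int s^2d\eta$, what remains is
\begin{equation*}
2X\,\frac{d^2y}{dX^2}=\frac4X\,y,\qquad\textrm{so that}\qquad y=c_2X^2+c_3X^{-1}.
\end{equation*}
(These two modes are the rotation and the translation of the jet.) Now $c_3=0$ by (\ref{growth}). Also $c_2=0$, by (\ref{growth}) in the interior case and by the last constraint of (\ref{T3}) in the boundary case.
\end{Proof}

\begin{Lemma}\label{energy}
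Along the same subsequence, $\mathcal E_I\to0$ for every $I$.
\end{Lemma}

\begin{Proof}
Take $h=\chi_1^2\phi$ in (\ref{T1}). By Lemmas \ref{outer} and \ref{limit}, and by (\ref{beta2}), we get $\|\nabla\phi\|_I\to0$ for every $I$. Then $h=\chi_1^2\varpi$ gives $\|\varpi\|_I\to0$. Put
\begin{equation*}
m=\varpi+6s\phi,\qquad M=\rho m=\rho\varpi+6\phi .
\end{equation*}
Since $\rho^{1/2}\varpi$ is bounded, $\|\br m\|_I\to0$. The function $s^{1/2}M$ and its gradient are bounded in $\|\cdot\|_I$.

Take $h=e^\ell\chi_1^2M$ in (\ref{T2}) and use (\ref{UW}). The following terms tend to zero:
\begin{itemize}
\item those containing $G$;
\item those with an uncompensated factor $O(1/a)$;
\item those bounded by $\int\br|m|(|\varpi|+|\nabla\varpi|+|\nabla\phi|)$, which include the remaining terms with $\nabla\ell$ and the errors $O(\br s)$ in (\ref{UW});
\item those in which the part $6\phi$ of $M$ meets the viscous term, the boundary term, or the drift $(-2/\sqrt3,-2t)$.
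\end{itemize}
Since $\rho'=2t\rho$, the drift $-2t\,\partial_\eta$ cancels the derivative of the weight in the viscous term. Also $s\varpi_\xi-s''\phi_\xi=s(m-4\phi)_\xi$. We are left with
\begin{equation}\label{en}
\int\chi_1^2\rho\Big(|\nabla\varpi|^2-\frac2{\sqrt3}\varpi\varpi_\xi\Big)+\int_S\chi_1^2\rho\varpi^2d\eta+2\int\chi_1^2\,\xi\,m\,(m-4\phi)_\xi=o(1).
\end{equation}

Integrate the term $\varpi\varpi_\xi$ in $\xi$, from the seam onwards. The first two integrals in (\ref{en}) become
\begin{equation*}
\int\chi_1^2\rho|\nabla\varpi|^2+\frac1{\sqrt3}\int_{\rm seam}\chi_1^2\rho\varpi^2|d\eta|+\Big(1-\frac1{\sqrt3}\Big)\int_S\chi_1^2\rho\varpi^2d\eta+o(1).
\end{equation*}
In the last integral of (\ref{en}) we may insert $\chi_2$, at an exponentially small cost. Its integrand is built from an exact divergence:
\begin{equation*}
2m(m-4\phi)_\xi=\big(m^2+4\phi_\eta^2-4\phi_\xi^2-24s\phi^2\big)_\xi-8(\phi_\xi\phi_\eta)_\eta .
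\end{equation*}
The gradient of $\xi\chi_1^2\chi_2$ is bounded, so after integration by parts the bulk terms are $o(1)$. In the interior case nothing else is left.

In the boundary case there remains
\begin{equation*}
L\int_S\chi_2\big(m^2+4\phi_\eta^2-4\beta^2s^2-24s\phi^2\big)d\eta\geq-CL\beta^2-CL\int_{-N}^N\phi(L,\eta)^2d\eta .
\end{equation*}
Here $N$ is a large absolute constant, chosen so that the part of $24s\phi^2$ with $|\eta|>N$ is absorbed by $4\phi_\eta^2$. The first term on the right tends to zero by (\ref{beta2}). The second is at most $C\|\phi\|(\|\phi\|+L\|\phi_\xi\|)$, with norms in $L^2((L/2,L)\times(-N,N))$. It tends to zero by Lemmas \ref{slow} and \ref{limit}.

So $\|\rho^{1/2}\nabla\varpi\|_I\to0$, and the integral of $\chi_1^2\rho\varpi^2$ over the seam tends to zero. It remains to integrate the inequality
\begin{equation*}
\rho\varpi^2\le(t\rho\varpi^2)_\eta+\varpi^2+\rho\varpi_\eta^2 ,
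\end{equation*}
which gives $\|\rho^{1/2}\varpi\|_I\to0$.
\end{Proof}

This completes the proof of Lemma \ref{apriori}. The last lemma was used in the proof of Lemma \ref{onto}. In it all derivatives are taken in $x$.

\begin{Lemma}\label{osc}
Let $\mathcal T$, $\phi$, $\Lambda$ and $e^*$ be as in the proof of Lemma \ref{onto}, and let $z=\nabla_x^\perp\phi$. Then $e^*z=0$ in $B$.
\end{Lemma}

\begin{Proof}
For $w\in C_c^\infty(B)$, the derivative at $\phi_0+w_0+\varepsilon w$ is $\mathcal T+\varepsilon\mathcal B$, where $\mathcal B=2Q(w,\cdot)$. We denote elements of $\Z$ by their first component. Choose a complement of $\ker\mathcal T$ defined by finitely many conditions $\int\phi\,g_i\,dx=0$ with $g_i\in C_c^\infty$. Choose a complement of the range in $\Y$ spanned by smooth compactly supported forces. Let $\mathcal G$ be the corresponding generalized inverse of $\mathcal T$.

By minimality, the codimension of the range does not drop for small $\varepsilon$. The Lyapunov--Schmidt reduction therefore gives $\Lambda\mathcal B(I+\varepsilon\mathcal G\mathcal B)^{-1}\phi=0$ for all small $\varepsilon$. In particular
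\begin{equation}\label{cubic}
\Lambda\,\mathcal B\mathcal G\mathcal B\mathcal G\mathcal B\,\phi=0 .
\end{equation}
We apply this with
\begin{equation*}
w=\chi(x)\sum_{j=1}^3\sin(Nk_j\cdot x),\qquad k_1=(0,-2),\quad k_2=(2,1),\quad k_3=(-2,1),
\end{equation*}
where $\chi\in C_c^\infty(B)$ and $N\to\infty$.

The linearized operator is $-\Delta_x^2$ plus terms of lower order. So for a force $g(x)e^{iNk\cdot x}$, with $g\in C_c^\infty$ and $k\neq0$, the equation has a formal solution of the form $e^{iNk\cdot x}\sum_jN^{-3-j}g_j(x)$ with $g_j\in C_c^\infty$. Its truncations solve the equation up to any power of $1/N$. They also satisfy the conditions defining the complement up to any power of $1/N$. Hence this series is the asymptotic expansion, in $C^\infty_{loc}$, of $\mathcal G$ applied to the force. Terms of zero frequency give smooth functions with bounds polynomial in $N$. Their pairing with the last, oscillating, factor $w$ in (\ref{cubic}) is $O(N^{-\infty})$.

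We compute the leading term of (\ref{cubic}) in three steps, with $k^\perp\cdot x=k^{(2)}x_1-k^{(1)}x_2$ for $k=(k^{(1)},k^{(2)})$.
\begin{itemize}
\item The wave $e^{iNk\cdot x}$ in $w$ produces in $\mathcal G\mathcal B\phi$ the amplitude $iN^{-1}z\cdot k/|k|^2$.
\item Applied to a wave with vector $k'$, the operator $\curl\mathcal B$ with the wave $k$ multiplies the amplitude by $N^4(k^\perp\cdot k')(|k'|^2-|k|^2)$. Then $\mathcal G$ divides it by $-N^4|k+k'|^4$.
\item We have $\Lambda\mathcal Bg=-2\int e^*(\nabla_x^\perp w,\nabla_x^\perp g)\,dx$. For opposite waves $\pm k$ this gives the factor $2N^2e^*(k,k)$.
\end{itemize}
The only triples of wave vectors with zero sum are $\pm(k_1,k_2,k_3)$, up to order. Because the phases are sines and the symbol is odd, their contributions add. Also $k_1^\perp\cdot k_2=k_2^\perp\cdot k_3=k_3^\perp\cdot k_1\neq0$. So the left-hand side of (\ref{cubic}) equals $cN\int\chi^3\Theta\,dx+O(1)$ with $c\neq0$, where
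\begin{equation*}
\Theta=\sum_{\rm cyclic}\frac{e^*(k_1,k_1)}{|k_1|^4}\,\big(|k_3|^2-|k_2|^2\big)\,z\cdot\Big(\frac{k_2}{|k_2|^2}+\frac{k_3}{|k_3|^2}\Big).
\end{equation*}
The first term of the sum vanishes, because $|k_2|=|k_3|$. Since $e^*$ is traceless, the other two give
\begin{multline*}
25\,\Theta=(3e^*_{11}+4e^*_{12})\Big(\frac25z_1+\frac3{10}z_2\Big)+(3e^*_{11}-4e^*_{12})\Big(\frac25z_1-\frac3{10}z_2\Big)\\
=\frac{12}5(e^*z)_1 .
\end{multline*}
As $\chi$ is arbitrary, $(e^*z)_1=0$ in $B$. Rotating the three vectors by a right angle gives $(e^*z)_2=0$.
\end{Proof}

\end{document}
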